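\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[The hydrodynamic tail of operator spreading]
{The hydrodynamic tail of operator spreading in charge-conserving random circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

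\begin{abstract}
We study the evolution $A(t)$ of a local observable under a one-dimensional Haar
random circuit with a conserved charge. The local dimension is fixed, and qubits
are included. We prove that $A(t)-\E A(t)$ has weight $O(rt^{-3/2})$ on every
subspace of operators of dimension $e^r$, for $(\log t)^{11}\le r\le ct$. For the
charge density, we deduce that the weight of the strings of length at most $r$
exceeds the diffusive contribution by a term of exact order $rt^{-3/2}$. This is
the power law predicted by Khemani, Vishwanath and Huse. As a second application,
every traceless local observable spreads ballistically, up to a weight
$O(t^{-1/2})$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the large time behavior of a local observable $A(t)$
evolved by a random quantum circuit which conserves a charge. Each site of $\bZ$
carries a qubit, whose two states have charges $0$ and $1$, and a neutral
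$q$-level system, $q\ge1$. The gates act on nearest neighbors in brickwork order
and are Haar distributed among the unitaries which conserve the charge. One
expands
\begin{equation}\label{expansion}
A(t)=\sum_{\mathsf s}a_{\mathsf s}(t)\,\mathsf s
\end{equation}
in an orthonormal basis of product operators, called strings. The sum of the
weights $\E|a_{\mathsf s}(t)|^2$ does not depend on $t$, and the problem is to
determine how it is shared between short and long strings.

Without a conservation law the weights evolve by a Markov chain, in which the ends
of a string perform biased random walks. Nahum, Vijay and Haah \cite{nvh} and von
Keyserlingk, Rakovszky, Pollmann and Sondhi \cite{krps} deduced that operators
spread at a positive speed $v_B$, the butterfly velocity. Circuits with a conserved
charge were introduced by Khemani, Vishwanath and Huse \cite{kvh} and by Rakovszky,
Pollmann and von Keyserlingk \cite{rpk}. They showed that, for the local charge
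$A=Z_0$, the mean $\E A(t)$ solves a discrete heat equation, so that its weight is
\begin{equation}\label{kappa}
\kappa_t=\frac{2}{4^{t}}\binom{2t-2}{t-1}\sim\frac1{2\sqrt{\pi t}}.
\end{equation}
At time $s$ a weight of order $s^{-3/2}$ is therefore lost by the mean. In the
picture proposed in \cite{kvh}, this weight then spreads at speed $v_B$, which
leaves a tail of density $(v_Bt-x)^{-3/2}$ behind the front. The corresponding law
$(v_Bt-x)^{-1/2}$ for out-of-time-order correlators is found in \cite{rpk}. In
particular, apart from the mean, the strings of length at most $r$ should be those
emitted in the last $r/(2v_B)$ steps, and their weight should be of order
$rt^{-3/2}$.

This picture rests on computations in the limit $q\to\infty$ (\cite{kvh}), on
circuits with long gates (\cite{rpk}) and on numerical evidence. See also
\cite{asx} for a related model, \cite{cgl} for upper bounds on the speed at low
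density, and \cite{kpr} for a heuristic study of the return of weight to short
strings. Works on convergence to unitary designs, such as \cite{hfcl,yada},
concern finite systems at times which are at least diffusive. For fixed $q$ there
are two obstacles to a proof. The weights do not satisfy a closed equation, and the
closed system for the second moments has coefficients of both signs (\cite{rpk}).
Moreover, when $q=1$ the gates act trivially in empty or full regions. These
regions, called voids, slow down the growth of R\'enyi entropies
(\cite{rpk2,huang}) and are expected to slow down dephasing (\cite{mdgv,mjg}). We
have not found in the literature a proof of the tail, or of ballistic spreading,
for any fixed $q$.

Here we establish both for every $q\ge1$. If $W_{\rm len}(r,t)$ denotes the weight
of the strings of length at most $r$ in $Z_0(t)$, one of our results reads
\begin{equation}\label{sample}
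c\,rt^{-3/2}\le W_{\rm len}(r,t)-\kappa_t\le C\,rt^{-3/2},
\qquad (\log t)^{11}\le r\le vt.
\end{equation}
The upper bound is the substantial one. It holds for any local observable, and
with the span of the short strings replaced by any subspace of comparable
dimension. See Theorem \ref{th1}.

To prove it, we regard $A(t)$ as a random vector in the Hilbert space of operators
and follow the spectrum of its density matrix $\varrho_t$. If most of the trace of
$\varrho_t$ comes from eigenvalues much smaller than $e^{-r}$, no subspace of
dimension $e^r$ carries much weight. The principle that linear growth of entropy
forces a positive speed is classical for random walks on groups (\cite{kv}), and
the use of entropy production to obtain local invariance goes back to \cite{gpv}.
We isolate the large eigenvalues by an operator convex function of $\varrho_t$.
This function is a subsolution of the averaged evolution, so that operator
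inequalities can take the place of the missing Markov property.

Three such inequalities are needed. The first bounds the return of weight to the
functions of the charges by a kernel $t^{-3/2}$. The second shows that all other
operators produce entropy, unless their right end lies in a void. The third shows
that this exception is rare. Its proof is a multiscale argument in the spirit of
\cite{ks,ds}, carried out for operators instead of trajectories. Together they give
a differential inequality in the spectral parameter, which is solved by a compound
Poisson process.

The model and the results are described in Section 2. Sections 3, 4 and 5 contain
the three inequalities, in the order above. Section 5 is needed only for $q=1$. In
Section 6 we study the entropy and prove Theorems \ref{th1}, \ref{th2} and
\ref{th3}.

\medskip
\noindent{\bf Notation.} Intervals are intervals of $\bZ$, and $|J|$ is the number
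of sites of $J$. We set $w(n)=(1+n)^{-3/2}$ and
$(f*g)_n=\sum_{s=0}^nf_{n-s}g_s$ for $n\ge0$. There is a constant $C_*$ such that
$w*w\le C_*w$. For a trace class operator $\sigma$ we write
$\sigma(O)=\Tr(\sigma O)$, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the trace and
Hilbert--Schmidt norms. Constants $c,C>0$ depend only on $q$ and on the parameters
shown as indices.

\section{Statement of results}

The Hilbert space of a site is $\mathfrak h=\bC^2\otimes\bC^q$. The charge at $x$
is $\eta_x=|1\rangle\langle1|\otimes1$, and we put $Z_x=1-2\eta_x$ and
$N_J=\sum_{x\in J}\eta_x$. An operator is local if it acts on finitely many sites.
Let $\tau$ be the normalized trace and $\cK$ the completion of the local operators
for the norm $\|B\|=\tau(B^*B)^{1/2}$. The operator norm of a local $B$ is denoted
$\|B\|_\infty$.

A unitary supported in a finite set $J$ is called \emph{conservative} if it
commutes with $N_J$. Let $\cB_t$ be the set of bonds $\{x,x+1\}$ with
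$x\equiv t-1\pmod 2$. A \emph{layer} on $\cB_t$ is a product of conservative gates,
one on each bond of $\cB_t$. If $V$ is a local unitary or a finite product of
layers, $\hat VB=VBV^*$ defines a unitary operator $\hat V$ on $\cK$.

\begin{definition}
Let $U_t$, $t\ge1$, be random layers on $\cB_t$ whose gates are independent and
Haar distributed on the group $U(q^2)\times U(2q^2)\times U(q^2)$ of conservative
two-site unitaries. For a local operator $A$, set
\[
A(t)=\hat U_t\cdots\hat U_1A,\qquad \bar A(t)=\E A(t).
\]
\end{definition}

This is the model of \cite{kvh}. For $q=1$ it is the qubit model of \cite{rpk}.

\begin{theorem}\label{th1}
There exists $c_0>0$ with the following property. Let $A$ be a local operator,
$t\ge3$ and $(\log t)^{11}\le r\le c_0t$. For every non-random orthogonal
projection $\Pi$ in $\cK$ of rank at most $e^r$,
\begin{equation}\label{main}
0\le \E\|\Pi A(t)\|^2-\|\Pi\bar A(t)\|^2\le C_A\,r\,t^{-3/2}.
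\end{equation}
\end{theorem}

The projection may depend on $t$, and $C_A$ does not depend on it. The restriction
$r\le c_0t$ cannot be removed, since $A(t)$ always lies in a non-random subspace of
dimension $e^{O(t)}$.

\begin{definition}
Fix an orthonormal basis of the one-site operators which contains $1$ and $Z$. A
string is a tensor product of basis elements, almost all equal to $1$. Its size is
the number of factors different from $1$. Its length is the number of sites of the
smallest interval containing these factors. With the notation \eqref{expansion},
the weight of a set of strings is the sum of $\E|a_{\mathsf s}(t)|^2$ over this
set. We denote by $W_{\rm size}(r,t)$ and $W_{\rm len}(r,t)$ the weights of the
strings of size, respectively length, at most $r$, and by $\rho_R(x,t)$ the weight
of those whose rightmost factor different from $1$ is at $x$.
\end{definition}

The next result gives the hydrodynamic tail and shows that \eqref{main} is sharp.

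\begin{theorem}\label{th2}
Let $A=Z_0$ and let $\kappa_t$ be given by \eqref{kappa}. There exist $v,c,C>0$
such that for $t\ge3$ and $(\log t)^{11}\le r\le vt$,
\[
c\,rt^{-3/2}\le W_{\rm len}(r,t)-\kappa_t\le C\,rt^{-3/2}.
\]
In particular $W_{\rm len}(r,t)\sim(4\pi t)^{-1/2}$ in this range if $r=o(t)$.
\end{theorem}

Spreading is often measured by the out-of-time-order commutator
\[
\mathcal C(x,t)=\tfrac12\,\E\|[A(t),V_x]\|^2,
\]
where $V_x$ is an independent Haar unitary on the whole space $\mathfrak h$ of the
site $x$.

\begin{theorem}\label{th3}
There exists $v>0$ such that the following holds for every local $A$ with
$\tau(A)=0$ and $\|A\|=1$.

(a). $W_{\rm size}(vt,t)\le C_At^{-1/2}$ for all $t\ge1$.

(b). $\liminf_{t\to\infty}t^{-1}\sum_x\mathcal C(x,t)\ge v$.

(c). If $A$ acts on the site $0$ only, then
$\liminf_{t\to\infty}t^{-1}\sum_xx\,\rho_R(x,t)\ge v/2$.
\end{theorem}

Part (c) is the positivity of the butterfly velocity. The exponent in (a) is
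optimal for $A=Z_0$, because then $W_{\rm size}(1,t)\ge\kappa_t$.

\begin{remark}
These results concern infinite temperature. They determine the order of the tail
after summation over the lengths. We do not prove that the lower limit in (c) is a
limit, and we do not obtain pointwise asymptotics of $\rho_R(x,t)$ or
$\mathcal C(x,t)$.
\end{remark}

\section{Diffusive estimates for the averaged evolution}

For a finite interval $J$, let $P_J$ be the Haar average of $\hat V$ over the
conservative unitaries supported in $J$. It is the orthogonal projection in $\cK$
onto the functions of $N_J$ tensored with arbitrary operators outside $J$. Note
that $P_J\le P_I$ if $I\subset J$. Put
\[
D_x=P_{\{x\}},\qquad D_J=\prod_{x\in J}D_x,\qquad D=D_\bZ,\qquad
M_t=\E\hat U_t=\prod_{b\in\cB_t}P_b.
\]
Infinite products converge strongly. One has $M_t\le D$ and $\hat U_tM_t=M_t$.

The range of $D$ is the space of square integrable functions of
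$\eta\in\{0,1\}^\bZ$ for the uniform product measure. Let $s_{xy}$ be the
conservative unitary which exchanges the sites $x$ and $y$. On $\Ran D$ one has
$P_{\{x,x+1\}}=(1+\hat s_{x,x+1})/2$. Hence $M_t$ acts there by \emph{stirring}:
the two sites of each bond of $\cB_t$ are exchanged with probability $1/2$,
independently.

Let $p_m(x,\cdot)$ be the law of the position of a label, initially at $x$, after
$m\ge1$ consecutive stirring steps. The parity of the first step will be clear from
the context. The bond containing the label performs a simple random walk. Thus
$p_m(x,\cdot)$ takes the values $2^{-m}\binom{m-1}{j}$, $0\le j<m$, on $m$
successive pairs of sites (\cite{kvh,rpk}). It is unimodal, supported in
$[x-m,x+m]$, and bounded by $m^{-1/2}$.

Since $M_t$ depends only on the parity of $t$, the spectral theorem for
$M_1M_2M_1$ gives, for $g\in\cK$ and $j\ge1$,
\begin{equation}\label{twoproj}
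\|M_j\cdots M_1g\|^2=\int_0^1\lambda^{j-1}\,d\nu(\lambda),
\end{equation}
where $\nu$ is a positive measure of mass at most $\|g\|^2$. The same holds with
the parities exchanged.

\subsection{A gradient estimate}

\begin{lemma}\label{lemgrad}
For every bond $b$ and all $s\ge0$, $n\ge1$,
\[
\|(1-P_b)M_{s+1}\cdots M_{s+n}\|^2\le Cw(n).
\]
\end{lemma}

\begin{proof}
We may assume $n\ge4$. Let $\|g\|=1$, $m=\lfloor n/2\rfloor$,
$h'=M_{s+m+2}\cdots M_{s+n}g$ and $h=M_{s+m+1}h'$. We first show that
\begin{equation}\label{dirichlet}
\sum_{b}\|(1-P_b)h\|^2\le2\big(\|h'\|^2-\|h\|^2\big)\le C/n.
\end{equation}
The second inequality follows from \eqref{twoproj}. The first is a form of the
detectability lemma (\cite{aav}). To check it, number the bonds $b_i$ of
$\cB_{s+m+1}$ from left to right and set $h_i=\prod_{l\le i}P_{b_l}h'$. These bonds
do not contribute to the sum. If $b$ joins $b_i$ to $b_{i+1}$, then $P_b$ fixes
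$h'$ and commutes with $P_{b_l}$ for $l\ne i,i+1$. Therefore
\[
\|(1-P_b)h\|\le\|(1-P_b)h_{i+1}\|\le\|h_{i+1}-h_{i-1}\|.
\]
The vectors $h_i-h_{i-1}$ are orthogonal and their sum is $h-h'$, which proves
\eqref{dirichlet}.

Choose $H:\bZ\to\bR$ with $H(x+1)-H(x)=4\|(1-P_{\{x,x+1\}})h\|$. For $x<y$, the
exchange $s_{xy}$ is a product of nearest neighbor exchanges in which each bond of
$[x,y]$ occurs at most twice. By the triangle inequality,
\begin{equation}\label{lip}
\|(1-\hat s_{xy})h\|\le H(y)-H(x),\qquad x<y.
\end{equation}
This property is preserved if $h$ is replaced by $M_th$ and $H$ by its average over
each bond of $\cB_t$. Indeed, if $\{x,y\}\in\cB_t$, both sides then vanish.
Otherwise write $M_th=\E\hat\pi h$, where $\pi$ is the stirring permutation, and
use $(1-\hat s_{xy})\hat\pi=\hat\pi(1-\hat s_{\pi x,\pi y})$ and $\pi x<\pi y$.

We apply this $m$ times. If $b\in\cB_{s+1}$ the lemma is trivial. Otherwise
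$b=\{x,x+1\}$ and $p_m(x+1,y)=p_m(x,y-2)$, so that
\[
2\|(1-P_b)M_{s+1}\cdots M_{s+m}h\|\le\sum_yp_m(x,y)\big(H(y+2)-H(y)\big).
\]
By the Cauchy--Schwarz inequality and \eqref{dirichlet}, the right-hand side is at
most $Cm^{-1/4}n^{-1/2}$.
\end{proof}

\begin{lemma}\label{lemmean}
Let $A$ be local with $\tau(A)=0$, and put
$\delta_t=\|\bar A(t-1)\|^2-\|\bar A(t)\|^2$. Then $\delta_t$ is non-increasing
for $t\ge2$, and
\[
\|\bar A(t)\|^2\le C_At^{-1/2},\qquad \delta_t\le C_At^{-3/2},\qquad t\ge1.
\]
If $A=Z_0$, then $\|\bar A(t)\|^2=\kappa_t$ and $\delta_t\ge ct^{-3/2}$.
\end{lemma}

\begin{proof}
One has $\bar A(t)=M_t\cdots M_1DA$, and $DA$ is a finite linear combination of the
orthonormal functions $Z_S=\prod_{x\in S}Z_x$, $S\ne\emptyset$. If $S_t$ is the
image of $S$ after $t$ stirring steps,
\[
\|M_t\cdots M_1Z_S\|^2=\sum_{S'}\bP(S_t=S')^2\le\max_{S'}\bP(S_t=S')
\le|S|\,t^{-1/2}.
\]
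The monotonicity follows from \eqref{twoproj}, and it gives
$\lfloor t/2\rfloor\delta_t\le\|\bar A(\lceil t/2\rceil)\|^2$. For $A=Z_0$ one has
$\|\bar A(t)\|^2=\sum_yp_t(0,y)^2=\kappa_t$. Thus $\delta_1=1/2$ and
$\delta_t=\kappa_{t-1}/(2t-2)$ for $t\ge2$.
\end{proof}

\subsection{Return of weight to functions of the charges}

For a bounded operator $O$ on $\cK$, set
\[
\cT_tO=\E\,\hat U_tO\hat U_t^*=\E\,\hat U_t^*O\hat U_t .
\]
The map $\cT_t$ preserves positivity, the identity and the trace, and
$(\cT_t\sigma)(O)=\sigma(\cT_tO)$. By invariance of the Haar measure, $\cT_tO$
commutes with $\hat V$ for every layer $V$ on $\cB_t$.

\begin{definition}\label{defsub}
Let $L\ge3$. A local operator $B$ is $L$-admissible if it is supported in $[-L,L]$
and
\[
\|B\|=1,\qquad \|B\|_\infty\le L,\qquad M_1B=0.
\]
For such $B$, put $\varrho_n=\E|B(n)\rangle\langle B(n)|$. This is a finite rank
operator on $\cK$ of trace one, and $\varrho_{n+1}=\cT_{n+1}\varrho_n$. A
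subsolution is a sequence $(\sigma_n)_{n\ge0}$ such that
\[
0\le\sigma_n\le\varrho_n,\qquad \sigma_{n+1}\le\cT_{n+1}\sigma_n .
\]
We write $F_n=\Tr\sigma_n$. This sequence is non-increasing and bounded by $1$.
\end{definition}

\begin{prop}\label{propreturn}
Every subsolution satisfies, for $n\ge1$,
\[
\sigma_n(D)\le C\sum_{s=1}^nw(n-s)\,\sigma_{s-1}(1-M_s).
\]
\end{prop}

\begin{proof}
Define $K_n=D$ and $K_{s-1}=K_sM_s$ for $1\le s\le n$. By Lemma \ref{lemgrad},
$\|K_s(1-P_b)\|^2\le Cw(n-s)$ for every bond $b$. A local $g$ has the finite
orthogonal decomposition
\[
g=\sum_Sg_S,\qquad
g_S=\prod_{b\in S}(1-P_b)\prod_{b\in\cB_s\setminus S}P_b\;g,
\]
where $S$ runs over the finite subsets of $\cB_s$. If $b\in S\setminus S'$, then
$\hat U_sg_{S'}$ does not depend on the gate at $b$, while $\hat U_sg_S$ has mean
zero with respect to this gate. Hence
$\E\|K_s\hat U_sg\|^2=\sum_S\E\|K_s\hat U_sg_S\|^2$. Now
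$\hat U_sg_\emptyset=M_sg$, and $\hat U_sg_S\in\Ran(1-P_b)$ for $b\in S$. It follows
that
\[
\cT_s(K_s^*K_s)\le K_{s-1}^*K_{s-1}+Cw(n-s)(1-M_s).
\]
Consequently
\[
\sigma_s(K_s^*K_s)\le\sigma_{s-1}(K_{s-1}^*K_{s-1})+Cw(n-s)\,\sigma_{s-1}(1-M_s).
\]
We sum over $s$ and use $\sigma_0(K_0^*K_0)\le\|K_0B\|^2=0$.
\end{proof}

\section{A coercive estimate at the rightmost defect}

We interpret $1-D_x$ as the presence of a \emph{defect} at $x$. The projections
\[
X_x=(1-D_x)D_{(x,\infty)},\qquad \sum_xX_x=1-D,
\]
give the position of the rightmost defect. After a layer has acted, this defect is
at least as likely to be at the right end of a gate as at the left end. A nearly
invariant state has this property for both parities at once, which is very
restrictive.

\subsection{Averaging over one gate}

For $b=\{x,x+1\}$ define the projection
\[
Q_b=\begin{cases}
1-P_b,& q\ge2,\\
(D_xD_{x+1}-P_b)+(1-D_x)(1-D_{x+1}),& q=1.
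\end{cases}
\]

\begin{lemma}\label{lemgate}
If $b=\{x,x+1\}\in\cB_t$, then
$\cT_t(1-D_{x+1})\ge\frac12(1-P_b)+\frac16Q_b$.
\end{lemma}

\begin{proof}
It is enough to work on the two sites of $b$. Let $\mathfrak v_0$, $\mathfrak v_1$,
$\mathfrak v_2$ be the eigenspaces of $N_b$, of dimensions $q^2$, $2q^2$, $q^2$.
The range of $1-P_b$ is the sum of the spaces
$\Hom(\mathfrak v_j,\mathfrak v_i)$, $i\ne j$, and of the spaces of traceless
operators on each $\mathfrak v_i$. Those which are not zero are irreducible,
non-trivial and pairwise inequivalent representations of the gate group. They are
preserved by $D_{x+1}$, which is the average over a subgroup. By Schur's lemma,
$\cT_tD_{x+1}$ acts on each of them as the scalar $\alpha$ equal to the proportion
of its dimension occupied by $\Ran D_{x+1}$.

The range of $D_{x+1}$ is spanned by the operators $B_x\otimes f(\eta_{x+1})$.
Counting dimensions gives
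\[
\alpha=0,\qquad \frac1{2q^2},\qquad \frac1{2q^2+1},\qquad \frac1{q^2+1}
\]
in the respective cases $|i-j|=2$, $|i-j|=1$, $i=j=1$ and $i=j\in\{0,2\}$. The last
case occurs only if $q\ge2$. Thus $\alpha\le1/3$, except when $q=1$ and $|i-j|=1$,
where $\alpha=1/2$. The exceptional spaces span the operators with exactly one
defect in $b$, that is, $\Ran(1-P_b-Q_b)$.
\end{proof}

Let $P_{>b}$ be the product of $P_{b'}$ over the bonds $b'$ of the same layer to
the right of $b$. Put
\[
X^{(t)}=\sum_{\{x,x+1\}\in\cB_t}X_{x+1},\qquad
\Lambda_t=\sum_{b\in\cB_t}Q_bP_{>b}.
\]
For $b=\{x,x+1\}\in\cB_t$, one has $X_{x+1}\ge(1-D_{x+1})P_{>b}$, and $P_{>b}$
commutes with $\hat U_t$. Since $\sum_{b\in\cB_t}(1-P_b)P_{>b}=1-M_t$, Lemma
\ref{lemgate} yields
\begin{equation}\label{parity}
\cT_t(1-D)\ge\cT_tX^{(t)}\ge\tfrac12(1-M_t)+\tfrac16\Lambda_t .
\end{equation}

\subsection{Nearly invariant states}

If $E$ is a set of configurations $\eta$ defined by finitely many sites, $\one_E$
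denotes the projection in $\cK$ given by left multiplication by its indicator
function. It commutes with every $D_x$. The projection
\[
\Omega_k=\sum_xX_x\,\one_{\{\eta\text{ is constant on }(x,x+k]\}}
\]
expresses that the rightmost defect is followed by a void of length $k$.

\begin{prop}\label{propcoercive}
Let $\sigma\ge0$ be of trace class on $\cK$. Assume that
$\|\hat V\sigma\hat V^*-\sigma\|_1\le\beta$ for every layer $V$ of either parity.

(a). If $q\ge2$, then $\sigma(1-D)\le6\beta$.

(b). If $q=1$, then $\sigma(1-D)\le C_k\beta+\sigma(\Omega_k)$ for every $k\ge2$.
\end{prop}

\begin{proof}
One has $\sigma(\cT_tX^{(t)})\le\sigma(X^{(t)})+\beta$, $X^{(1)}+X^{(2)}=1-D$ and
$1-M_t\ge1-D$. Adding \eqref{parity} for $t=1,2$, we obtain
\begin{equation}\label{active}
\sigma(\Lambda_1+\Lambda_2)\le12\beta .
\end{equation}
If $q\ge2$, then $\Lambda_t=1-M_t\ge1-D$, and (a) follows.

Let $q=1$. The left and right multiplications by the $\eta_x$ are commuting
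projections in $\cK$. Their joint spectral measure, evaluated in $\sigma$, is a
finite measure $\mu$ on pairs of configurations $(\eta,\eta')$. The projection
$1-D_x$ corresponds to the event $\eta_x\ne\eta_x'$. Let $X$ be the position of the
rightmost defect, and $\Xi$ the event that $X$ exists and that $X-1$ is also a
defect. We claim that
\begin{equation}\label{xi}
\mu(\Xi)\le12\beta .
\end{equation}
Indeed, let $b=\{x-1,x\}\in\cB_t$. The projections $D_y$, $y\in\bZ$, and $P_{b'}$,
$b'\in\cB_t$, all commute, so we may treat them as indicator functions. Where
$(1-D_{x-1})X_x=1$ one has $P_b=0$. The rightmost $b'\in\cB_t$ with $P_{b'}=0$ is
then either $b$, which contains two defects, or a bond to the right of $b$, which
contains none. In both cases $Q_{b'}P_{>b'}=1$. So the projection associated with
$\Xi$ is at most $\Lambda_1+\Lambda_2$, and \eqref{active} gives \eqref{xi}.

We now use a controlled exchange, or Fredkin gate (\cite{ft}). Fix $1\le i<k$ and
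put $y=x+i$. Let $h$ be the gate on $\{y,y+1\}$ which is the Hadamard matrix on the
states of charge one and the identity on the others. Up to signs,
$h\,(-1)^{\eta_x\eta_y}h$ permutes the configurations: it exchanges $\eta_y$ and
$\eta_{y+1}$ if $\eta_x=1$, and does nothing otherwise. By moving $x$ next to $y$
and back, one writes it as a product of at most $2k$ conservative gates in
$[x,x+k]$. Apply it simultaneously for all $x$ in one residue class modulo $2k+2$.
The result is a product of at most $2k$ layers. It acts on the pairs by a map
$\Phi$ which transforms $\eta$ and $\eta'$ by the same rule. By the hypothesis and
\eqref{xi},
\[
\mu(\Phi^{-1}\Xi)\le(12+2k)\beta .
\]
Suppose that $X$ belongs to the residue class and that
$\eta_{X+i}\ne\eta_{X+i+1}$. Then $\Phi$ exchanges these two values in exactly one
of $\eta$ and $\eta'$. It creates defects at $X+i$ and $X+i+1$, and none further to
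the right. Hence $\Phi(\eta,\eta')\in\Xi$. Summing over $i$ and over the residue
classes, we find $\sigma(1-D-\Omega_k)\le C_k\beta$.
\end{proof}

\section{Voids in the qubit case}

In this section $q=1$. For $s\le t$ put $\cT_{s,t}=\cT_{s+1}\cdots\cT_t$, so that
$\sigma_t(O)\le\sigma_s(\cT_{s,t}O)$ for every subsolution and every $O\ge0$. The
space $\cK$ is a tensor product over the sites. An operator on $\cK$ is
\emph{localized} in $J$ if it acts only on the factors in $J$. In this case
$\cT_{s,t}O$ is localized within distance $t-s$ of $J$. By independence of the
gates,
\begin{equation}\label{factor}
\cT_{s,t}(OO')=(\cT_{s,t}O)(\cT_{s,t}O')
\end{equation}
if $O$ and $O'$ are localized in sets at distance greater than $2(t-s)$.

\subsection{Local gradients}

Let $J$ be a finite interval with $|J|\ge2$. Let $\cV(J)$ consist of the unitaries
$Z_y$ and $s_{yz}$ with $y,z\in J$, $y<z$. It has at most $|J|^2$ elements, and the
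corresponding $\hat V$ are selfadjoint. Set
\[
\Gamma_J(E)=\sum_{V\in\cV(J)}(1-\hat V)\one_E(1-\hat V),\qquad
\Gamma_J=\sum_{V\in\cV(J)}(1-\hat V)^2 .
\]
Identify $J$ with $[1,|J|]$, and let $S_z$ be the average of $\hat\pi$ over the
permutations $\pi$ of the first $z$ sites. Then $D_y=(1+\hat Z_y)/2$,
$P_J=D_JS_{|J|}$ and $S_z=S_{z-1}z^{-1}\sum_{y\le z}\hat s_{yz}$, with $s_{zz}=1$.
By telescoping,
\begin{equation}\label{telescope}
1-P_J=\sum_y\tfrac12D_{[1,y)}(1-\hat Z_y)
+\sum_{y<z}\tfrac1zD_JS_{z-1}(1-\hat s_{yz}).
\end{equation}

\begin{lemma}\label{lemdetect}
Let $s\le t-2$, and let $I$ be the interval $J$ enlarged by $t-s+1$ sites on each
side. Then $\Gamma_J\le C|I|^8\,\cT_{s,t}(1-D_I)$.
\end{lemma}

\begin{proof}
Let $J'$ be $J$ enlarged by $t-s$ sites on each side, and $U=U_t\cdots U_{s+1}$. If
$V$ is conservative and supported in $J$, then $UVU^*$ is conservative and
supported in $J'$. Hence $\hat U^*P_{J'}\hat U\le P_J$, and
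\[
\Gamma_J\le4|J|^2(1-P_J)\le4|J|^2\,\cT_{s,t}(1-P_{J'}).
\]
As for \eqref{lip}, one has $\|(1-\hat V)g\|\le4\sum_{b\subset J'}\|(1-P_b)g\|$ for
$V\in\cV(J')$. With \eqref{telescope}, this gives
$1-P_{J'}\le16|J'|^5\sum_{b\subset J'}(1-P_b)$. It remains to prove that
\begin{equation}\label{bond}
\cT_{t-2,t}(1-P_b)\le48\,\cT_{t-2,t}(1-D_I),\qquad b\subset J'.
\end{equation}
If $b\in\cB_t$, Lemma \ref{lemgate} gives
$\cT_t(1-P_b)=1-P_b\le2\cT_t(1-D_I)$. Let $b\in\cB_{t-1}$, and put
$P'=P_{b_-}P_{b_+}$, where $b_\pm\in\cB_t$ are the two bonds which meet $b$. Their
gates act trivially on $\Ran P'$, and the other gates of $U_t$ commute with $P_b$.
Thus $\|(1-P_b)\hat U_tg\|\le\|(1-P_b)g\|+2\|(1-P')g\|$, and
\[
\cT_t(1-P_b)\le2(1-P_b)+8(1-P').
\]
Lemma \ref{lemgate} and the inequality $P'\le D_b$ show that
\[
\cT_{t-1}(1-P_b)=1-P_b\le2\cT_{t-1}(1-P'),\qquad 1-P'\le4\cT_t(1-D_I).
\]
These three estimates imply \eqref{bond}.
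\end{proof}

\subsection{Passage from one scale to the next}

Let $k\ge2^{16}$. Define
\[
\ell_j=k^{2^j},\qquad t_j=\sum_{i<j}\ell_i^6,\qquad R_j=k+t_j,\qquad
\theta_j=\tfrac18+\sum_{i<j}\ell_i^{-1/4}.
\]
Then $\theta_j\le1/4$, $t_{j+1}\le2\ell_j^6$ and $R_{j+1}\le3\ell_j^6$. Fix
$x\in\bZ$ and put $J_j=[x-R_j,x+R_j]$. Let $E_j$ be the set of configurations for
which some interval $I\subset J_j$ with $|I|=\ell_j$ satisfies
\[
\min(N_I,\ell_j-N_I)<\theta_j\ell_j .
\]
Define $E_j^+$ in the same way, with $\theta_j\ell_j+1$ on the right-hand side.
Below, $a$ denotes a numerical constant which may increase from line to line.

\begin{lemma}\label{lemld}
Let $\eta\notin E_{j+1}$. Apply to $\eta$ a uniform random permutation of an initial
segment $S$ of $J_{j+1}$, possibly empty, and then $\ell_j^6$ consecutive stirring
steps. The resulting configuration belongs to $E_j^+$ with probability at most
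$2|J_j|e^{-\sqrt{\ell_j}/8}$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_j$ and $\theta'=\theta_{j+1}$. Every interval $I\subset J_{j+1}$
satisfies $\sum_I\eta\ge\theta'(|I|-\ell^2)$. Let $\bar\eta$ be the mean
configuration after the permutation. Using this bound for $S$ and for
$I\setminus S$, we get $\sum_I\bar\eta\ge\theta'(|I|-2\ell^2)$. For $y\in J_j$, the
sets $\{z:p_{\ell^6}(y,z)>u\}$, $u>0$, are subintervals of $J_{j+1}$, and they are
empty for $u\ge\ell^{-3}$. Integrating in $u$, we see that the final mean
occupation of $y$ is at least $\theta'(1-2/\ell)$. If $I\subset J_j$ has $\ell$
sites, its final charge $N$ therefore satisfies
\[
\E N\ge\theta_j\ell+\ell^{3/4}-1 .
\]

Concentration follows from the negative correlation of symmetric exclusion
(\cite[Ch.~VIII]{lig}), which can be checked directly here. Let $g_y>0$. If the
sites of a finite set are permuted uniformly, Maclaurin's inequality bounds the
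mean of $\prod_yg_y^{\eta_y}$ by the same product with $g$ replaced by its average
on that set. Apply this at each step, backwards in time, starting from
$g=e^{-\lambda}$ on $I$ and $g=1$ elsewhere. For $\lambda>0$ we obtain
\[
\E e^{-\lambda N}\le\exp\big(-(1-e^{-\lambda})\E N\big)
\le\exp\big(-\lambda\E N+\lambda^2\ell/2\big).
\]
Hence
$\bP(N<\theta_j\ell+1)\le\exp(-(\ell^{3/4}-2)^2/(2\ell))\le e^{-\sqrt\ell/8}$. The
same argument applies to $\ell-N$, and we sum over $I$.
\end{proof}

\begin{lemma}\label{lemstep}
If $t-s=\ell_j^6$, then
\[
\cT_{s,t}\Gamma_{J_j}(E_j)\le
\ell_j^a\Big(\Gamma_{J_{j+1}}(E_{j+1})+e^{-\sqrt{\ell_j}/8}\,\Gamma_{J_{j+1}}\Big).
\]
\end{lemma}

\begin{proof}
Let $U=U_t\cdots U_{s+1}$, $V\in\cV(J_j)$ and $g\in\cK$. The unitary $U^*VU$ is
conservative and supported in $J_{j+1}$, so that $(1-\hat V)\hat UP_{J_{j+1}}=0$.
Since $V$ changes the charge of an interval by at most one,
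$\hat V\one_{E_j}\hat V\le\one_{E_j^+}$. Consequently
\[
\|\one_{E_j}(1-\hat V)\hat Ug\|\le2\|\one_{E_j^+}\hat U(1-P_{J_{j+1}})g\| .
\]
Insert \eqref{telescope}. For $V'\in\cV(J_{j+1})$, the coefficient of $1-\hat V'$
in that formula is a number in $[0,1]$ times $\E\hat Y$. Here $Y=Y_{V'}$ is a
random diagonal unitary times a uniform permutation of an initial segment of
$J_{j+1}$, and we take it independent of $U$. The inequalities of Cauchy--Schwarz
and Jensen give
\[
\E\|\one_{E_j}(1-\hat V)\hat Ug\|^2\le4|J_{j+1}|^2
\sum_{V'\in\cV(J_{j+1})}\E\|\one_{E_j^+}\hat U\hat Y(1-\hat V')g\|^2 .
\]
If $f$ is the indicator function of $E_j^+$, the operator
$\E\,\hat Y^*\hat U^*\one_{E_j^+}\hat U\hat Y$ is left multiplication by
$\E\,Y^*(M_{s+1}\cdots M_tf)Y$. This function of $\eta$ is the probability
considered in Lemma \ref{lemld}. The operator is thus at most
$\one_{E_{j+1}}+2|J_j|e^{-\sqrt{\ell_j}/8}$. Summing over $V$ ends the proof.
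\end{proof}

\subsection{The weight of voids}

\begin{prop}\label{propvoid}
For every $\epsilon>0$ there exists $k$ such that, for every $L$-admissible $B$ and
every subsolution,
\[
\sigma_n(\Omega_k)\le\epsilon\,(w*F)_n+C_\epsilon(\log L)^{11}w(n),\qquad n\ge0.
\]
\end{prop}

\begin{proof}
Fix $n$ and let $m\ge0$ be defined by $t_m\le n<t_{m+1}$. For $x\in\bZ$ and
$0\le j\le m$, set
\[
\Theta_j(x)=\cT_{n-t_j,n}D_{(x+4R_j,\infty)},\qquad
O_j(x)=\Gamma_{J_j}(E_j)\,\Theta_j(x),
\]
\[
\alpha_j=\sum_{|x|\le L+n}\sigma_{n-t_j}(O_j(x)).
\]
The two factors of $O_j(x)$ are non-negative and localized in disjoint sets. A
configuration which is constant on $(x,x+k]$ belongs to $E_0$, and
$\Gamma_{J_0}(E_0)\ge4(1-D_x)\one_{E_0}$. Since $B(n)$ is supported in
$[-L-n,L+n]$, it follows that $\sigma_n(\Omega_k)\le\alpha_0$.

Let $j<m$. The operator $O_j(x)$ increases if $4R_j$ is replaced by $4R_{j+1}$ in
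the definition of $\Theta_j(x)$. After this change \eqref{factor} applies, and
Lemma \ref{lemstep} gives
\[
\cT_{n-t_{j+1},n-t_j}O_j(x)\le\ell_j^a\Big(O_{j+1}(x)
+e^{-\sqrt{\ell_j}/8}\,\Gamma_{J_{j+1}}\Theta_{j+1}(x)\Big).
\]
Let $I$ be $J_{j+1}$ enlarged by $t_{j+1}+1$ sites on each side. Its distance to
$(x+4R_{j+1},\infty)$ is greater than $2t_{j+1}$. By Lemma \ref{lemdetect} and
\eqref{factor},
\begin{align*}
\Gamma_{J_{j+1}}\Theta_{j+1}(x)
&\le\ell_j^a\,\cT_{n-t_{j+1},n}\big((1-D_I)D_{(x+4R_{j+1},\infty)}\big)\\
&\le\ell_j^a\sum_{|y-x|\le4R_{j+1}}\cT_{n-t_{j+1},n}X_y .
\end{align*}
Because $\sum_yX_y\le1$, the sum of these operators over $x$ is at most
$\ell_j^a(8R_{j+1}+1)$, whatever the number of sites $x$. We arrive at
\[
\alpha_j\le\ell_j^a\big(\alpha_{j+1}+e^{-\sqrt{\ell_j}/8}F_{n-t_{j+1}}\big).
\]
We now fix $a$. Since $\ell_0\cdots\ell_j\le\ell_j^2=\ell_{j+1}$, iteration yields
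\begin{equation}\label{iterated}
\sigma_n(\Omega_k)\le\sum_{j<m}\ell_j^{2a}e^{-\sqrt{\ell_j}/8}F_{n-t_{j+1}}
+\ell_m^a\alpha_m .
\end{equation}
If $k$ is large enough, $\ell_j^{2a}e^{-\sqrt{\ell_j}/8}\le\epsilon\,w(t_{j+1})$ for
all $j$, and the sum is at most $\epsilon(w*F)_n$.

For the last term we use $O_m(x)\le\Gamma_{J_m}(E_m)$, $\sigma_s\le\varrho_s$ and
$\|B(s)\|_\infty\le L$. By Hoeffding's inequality, $E_m$ has uniform measure at
most $2|J_m|e^{-\ell_m/8}$. Hence
$\|\one_{E_m}(1-\hat V)B(s)\|^2\le8L^2|J_m|e^{-\ell_m/8}$ for every $V$. As
$n<2\ell_m^6$,
\[
\ell_m^a\alpha_m\le8L^2(2L+2n+1)\,\ell_m^a|J_m|^3e^{-\ell_m/8}
\le CL^3e^{-n^{1/7}} .
\]
If $n^{1/7}\ge6\log L$, this is at most $Cw(n)$. In the opposite case, simply
$\sigma_n(\Omega_k)\le1\le C(\log L)^{11}w(n)$.
\end{proof}

\section{Entropy production and time-decay of the weight}

\subsection{A family of subsolutions}

Let $B$ be $L$-admissible. For $u\in\bR$ and $\lambda\ge0$, put
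\[
\varphi_u(\lambda)=\lambda\log(1+e^u\lambda),\qquad
\psi_u(\lambda)=\partial_u\varphi_u(\lambda)=\frac{\lambda^2}{\lambda+e^{-u}} .
\]
From now on
\[
\sigma_n=\psi_u(\varrho_n),\qquad G_n=\Tr\varphi_u(\varrho_n),\qquad
\Delta_n=G_n-G_{n+1}.
\]
Thus $F_n=\Tr\sigma_n=\partial_uG_n$. It is roughly the sum of the eigenvalues of
$\varrho_n$ which exceed $e^{-u}$. All constants below are independent of $u$, $B$
and $L$.

\begin{lemma}\label{lementropy}
The sequence $(\sigma_n)$ is a subsolution. For $n\ge1$, $\sigma_n$ commutes with
$\hat V$ for every layer $V$ on $\cB_n$. Moreover $\Delta_n\ge0$ and
\[
\beta_n:=\|\sigma_n-\sigma_{n+1}\|_1\le4\sqrt{F_n\Delta_n},\qquad n\ge0 .
\]
\end{lemma}

\begin{proof}
For given $n$ we can work in a finite-dimensional subspace which contains
$\Ran\varrho_n$ and is invariant under the layers on $\cB_{n+1}$. The function
$\psi_u(\lambda)=\lambda-e^{-u}+e^{-2u}(\lambda+e^{-u})^{-1}$ is operator convex,
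because the inverse is, and $0\le\psi_u(\lambda)\le\lambda$. As $\cT_{n+1}$ is an
average of unitary conjugations,
$\psi_u(\cT_{n+1}\varrho_n)\le\cT_{n+1}\psi_u(\varrho_n)$. This is the first
assertion. The second holds for $\varrho_n$, hence for its functions.

The last one is an instance of Klein's inequality (\cite{car}). We claim that
\begin{equation}\label{bregman}
\varphi_u(\lambda)-\varphi_u(\lambda')-\varphi_u'(\lambda')(\lambda-\lambda')
\ge\tfrac14\big(\psi_u(\lambda)^{1/2}-\psi_u(\lambda')^{1/2}\big)^2 .
\end{equation}
By scaling we may take $u=0$. Put $y=1+\lambda$ and $z=1+\lambda'$. Since
$\varphi_0''(\lambda)\ge(1+\lambda)^{-1}$, the left-hand side is at least
$y\log(y/z)-y+z\ge(\sqrt y-\sqrt z)^2$. The derivative of $\psi_0^{1/2}$ lies
between $0$ and $(1+\lambda)^{-1/2}$, which proves \eqref{bregman}.

Let $(e_i)$ and $(e_j')$ be orthonormal eigenbases of $\varrho_n$ and
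$\varrho_{n+1}$. Apply \eqref{bregman} to the corresponding eigenvalues, multiply
by $|\langle e_i,e_j'\rangle|^2$ and sum. The linear term gives
$\Tr\varphi_u'(\varrho_{n+1})(\varrho_n-\varrho_{n+1})$, which vanishes because
$\cT_{n+1}$ fixes $\varphi_u'(\varrho_{n+1})$. Hence
$\Delta_n\ge\frac14\|\sigma_n^{1/2}-\sigma_{n+1}^{1/2}\|_2^2$. It remains to note
that
\[
\beta_n\le(F_n^{1/2}+F_{n+1}^{1/2})\|\sigma_n^{1/2}-\sigma_{n+1}^{1/2}\|_2
\]
and that $F_{n+1}\le F_n$.
\end{proof}

\begin{prop}\label{proprenewal}
For all $n\ge0$,
\[
F_n\le C(\log L)^{11}w(n)+C(w*\Delta)_n .
\]
\end{prop}

\begin{proof}
Put $d_n=\sigma_n(1-D)$ and $\gamma=(\log L)^{11}\ge1$. For $s\ge1$ one has
$\cT_s\sigma_s=\sigma_s$, so that \eqref{parity} gives
\[
\sigma_{s-1}(1-M_s)\le\sigma_s(1-M_s)+\beta_{s-1}\le2d_s+\beta_{s-1}.
\]
Since $F_n=d_n+\sigma_n(D)$ and $F_0\le w(0)$, Proposition \ref{propreturn} implies
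\begin{equation}\label{r1}
F\le w+C_1\,w*(d+\beta).
\end{equation}
Choose $\epsilon=(4C_1C_*^2)^{-1}$. For $n\ge1$, Lemma \ref{lementropy} shows that
$\sigma_n$ satisfies the hypothesis of Proposition \ref{propcoercive} with
$2\beta_n$ in place of $\beta$. Using also Proposition \ref{propvoid} when $q=1$,
we obtain
\[
d_n\le C\beta_n+\epsilon(w*F)_n+C\gamma w(n).
\]
This is true for $n=0$ as well. For any $\epsilon'>0$ one has
$\beta\le\epsilon'F+4\Delta/\epsilon'$, and $F\le w*F$. With $\epsilon'$ small,
\[
d+\beta\le2\epsilon\,w*F+C(\gamma w+\Delta).
\]
Let $f=\gamma w+w*\Delta$, so that $w*f\le C_*f$. Substitution in \eqref{r1} gives
\[
F\le(2C_*)^{-1}w*F+Cf .
\]
The finite number $z=\max_{s\le n}F_s/f_s$ thus satisfies $z\le z/2+C$, which
proves the proposition.
\end{proof}

\subsection{Integration in the spectral parameter}

\begin{theorem}\label{thpiece}
There exists $c_1>0$ such that, if $B$ is $L$-admissible and
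$(\log L)^{11}+\log n\le r\le c_1n$, every non-random orthogonal projection $\Pi$
of rank at most $e^r$ satisfies
\[
\E\|\Pi B(n)\|^2\le Crn^{-3/2}.
\]
\end{theorem}

\begin{proof}
We now display the dependence on $u$. Set $G_m=G_0$ for $m<0$. Let $\xi$ be a
positive integer random variable with $\bP(\xi\ge j)=j^{-3/2}$. For $m\ge1$,
\[
(w*\Delta)_{m-1}=\sum_{j\ge1}\bP(\xi\ge j)(G_{m-j}-G_{m-j+1})
=\E\,[G_{m-\xi}-G_m].
\]
Since $\partial_uG_m=F_m\le\min(1,F_{m-1})$, Proposition \ref{proprenewal} gives
\begin{equation}\label{ode}
\partial_uG_m(u)\le a_m+C_2\,\E\,[G_{m-\xi}(u)-G_m(u)],
\qquad m\in\bZ,\ u\in\bR,
\end{equation}
where $a_m=\min(1,Crm^{-3/2})$ for $m\ge1$ and $a_m=1$ for $m\le0$.

Let $S(\cdot)$ be the compound Poisson process with rate $C_2$ and jumps
distributed as $\xi$. The functions $G_m(u)$ and $\partial_uG_m(u)$ are bounded
uniformly in $m$, locally in $u$. Hence \eqref{ode} implies, for $u<4r$,
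\[
\frac{d}{du}\,\E\,G_{n-S(4r-u)}(u)\le\E\,a_{n-S(4r-u)} .
\]
We integrate over $[-2r,4r]$ and use $G_m(u)\le e^u$. This yields
\[
G_n(4r)\le e^{-2r}+6r\Big(Crn^{-3/2}+\bP\big(S(6r)>n/2\big)\Big).
\]
As $\E\xi<\infty$, we can choose $c_1$ so that $\E S(6r)\le n/4$. A jump larger
than $n$ occurs before time $6r$ with probability at most $Crn^{-3/2}$. The sum of
the other jumps has variance $6rC_2\E[\xi^2;\xi\le n]\le Crn^{1/2}$. By Chebyshev's
inequality, $\bP(S(6r)>n/2)\le Crn^{-3/2}$. Since $e^{-2r}\le n^{-2}$, we get
$G_n(4r)\le Cr^2n^{-3/2}$.

The function $F_n=\partial_uG_n$ is increasing in $u$ and $G_n\ge0$, so that
$rF_n(3r)\le G_n(4r)$. Finally $\lambda\le\psi_u(\lambda)+e^{-u}$, and therefore
\[
\E\|\Pi B(n)\|^2=\varrho_n(\Pi)\le F_n(3r)+e^{-3r}\Tr\Pi\le Crn^{-3/2}.
\qedhere
\]
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{th1}]
The middle term of \eqref{main} equals $\E\|\Pi(A(t)-\bar A(t))\|^2$. We may thus
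assume that $\tau(A)=0$ and, by increasing $C_A$, that $t$ is large. Put
\[
B_s=(1-M_s)\bar A(s-1)=\bar A(s-1)-\bar A(s).
\]
Then $\|B_s\|^2=\delta_s$ and $\|B_s\|_\infty\le2\|A\|_\infty$. From
$\hat U_s\bar A(s-1)=\bar A(s)+\hat U_sB_s$ we deduce
\[
A(t)=\bar A(t)+\sum_{s=1}^t\hat U_t\cdots\hat U_sB_s ,
\]
which is an exact form of the emission picture of \cite{kvh}. The term of index $s$
has mean zero with respect to $U_s$, and the later terms do not depend on $U_s$.
Hence
\begin{equation}\label{emission}
\E\|\Pi A(t)\|^2-\|\Pi\bar A(t)\|^2
=\sum_{s=1}^t\E\|\Pi\hat U_t\cdots\hat U_sB_s\|^2 .
\end{equation}
The terms with $\delta_s<t^{-4}$ contribute at most $t^{-3}$. For the others,
$B_s/\|B_s\|$ is $L$-admissible with $L=t^3$, after a translation by one site if
$s$ is even. It evolves during $n=t-s+1$ steps. Let $r'=4^{11}r$, so that
$r'\ge(\log L)^{11}+\log n$, and take $c_0=4^{-11}c_1/2$.

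If $n\ge r'/c_1$, Theorem \ref{thpiece} and Lemma \ref{lemmean} bound the term of
index $s$ by $C_Ar\,n^{-3/2}s^{-3/2}$. The sum of these bounds is at most
$C_Art^{-3/2}$. There remain at most $r'/c_1$ terms. Since $r'/c_1\le t/2$, they
have $s>t/2$, and each of them is at most $\delta_s\le C_At^{-3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
The operator $Z_0(t)$ is supported in a non-random interval of $2t$ sites. Let
$\Pi$ project onto the strings of length at most $r$ in this interval. Its rank is
at most $2t(4q^2)^r\le e^{Cr}$. Moreover $\E\|\Pi A(t)\|^2=W_{\rm len}(r,t)$ and
$\|\Pi\bar A(t)\|^2=\kappa_t$. Theorem \ref{th1}, with $Cr$ in place of $r$, gives
the upper bound when $v$ is small.

For the lower bound, observe that $B_s$ is a linear combination of the $Z_y$. After
$n$ layers it contains only strings of length at most $2n$. In \eqref{emission},
the last $\lfloor r/2\rfloor$ terms are therefore equal to $\delta_s$. By Lemma
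\ref{lemmean} their sum is at least $crt^{-3/2}$, since $r\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
(a). For large $t$, $A(t)$ is supported in a non-random interval of $3t$ sites. The
number of strings of size at most $vt$ in this interval is at most
\[
\sum_{j\le vt}\binom{3t}{j}(4q^2)^j\le(12eq^2/v)^{vt}\le e^{c_0t},
\]
if $v$ is small. Theorem \ref{th1} with $r=c_0t$ and Lemma \ref{lemmean} give the
result.

(b). The average of $\hat V_x$ is the projection onto the strings equal to $1$ at
$x$. Hence $\mathcal C(x,t)$ is the weight of the other strings, and
$\sum_x\mathcal C(x,t)$ is the mean size. By (a) it is at least
$vt(1-C_At^{-1/2})$.

(c). The exchange $s_{01}$ belongs to the gate group. So the law of $A(1)$, and
then that of $A(t)$ for $t\ge1$, is invariant under the reflection $x\mapsto1-x$.
The mean positions of the two ends of a string thus add up to $1$. It follows that
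$\sum_xx\rho_R(x,t)$ is half the mean length, which is at least half the mean size.
\end{proof}

\begin{thebibliography}{99}

\bibitem{asx} L. Agarwal, S. Sahu, S. Xu, Charge transport, information scrambling
and quantum operator-coherence in a many-body system with $U(1)$ symmetry,
arXiv:2210.14828.

\bibitem{aav} A. Anshu, I. Arad, T. Vidick, Simple proof of the detectability lemma
and spectral gap amplification, Phys. Rev. B 93 (2016), 205142.

\bibitem{car} E. Carlen, Trace inequalities and quantum entropy: an introductory
course, Contemp. Math. 529 (2010), 73--140.

\bibitem{cgl} X. Chen, Y. Gu, A. Lucas, Many-body quantum dynamics slows down at
low density, SciPost Phys. 9 (2020), 071.

\bibitem{ds} R. S. dos Santos, Non-trivial linear bounds for a random walk driven
by a simple symmetric exclusion process, Electron. J. Probab. 19 (2014).

\bibitem{ft} E. Fredkin, T. Toffoli, Conservative logic, Internat. J. Theoret.
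Phys. 21 (1982), 219--253.

\bibitem{gpv} M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, Nonlinear diffusion
limit for a system with nearest neighbor interactions, Comm. Math. Phys. 118
(1988), 31--59.

\bibitem{hfcl} S. N. Hearth, M. O. Flynn, A. Chandran, C. R. Laumann, Unitary
$k$-designs from random number-conserving quantum circuits, arXiv:2306.01035.

\bibitem{huang} Y. Huang, Dynamics of R\'enyi entanglement entropy in local quantum
circuits with charge conservation, arXiv:1902.00977.

\bibitem{kv} V. A. Kaimanovich, A. M. Vershik, Random walks on discrete groups:
boundary and entropy, Ann. Probab. 11 (1983), 457--490.

\bibitem{ks} H. Kesten, V. Sidoravicius, The spread of a rumor or infection in a
moving population, Ann. Probab. 33 (2005), 2402--2462.

\bibitem{kpr} C. von Keyserlingk, F. Pollmann, T. Rakovszky, Operator backflow and
the classical simulation of quantum transport, Phys. Rev. B 105 (2022), 245101.

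\bibitem{krps} C. von Keyserlingk, T. Rakovszky, F. Pollmann, S. L. Sondhi,
Operator hydrodynamics, OTOCs, and entanglement growth in systems without
conservation laws, Phys. Rev. X 8 (2018), 021013.

\bibitem{kvh} V. Khemani, A. Vishwanath, D. A. Huse, Operator spreading and the
emergence of dissipative hydrodynamics under unitary evolution with conservation
laws, Phys. Rev. X 8 (2018), 031057.

\bibitem{lig} T. M. Liggett, Interacting Particle Systems, Springer, New York,
1985.

\bibitem{mdgv} E. McCulloch, J. De Nardis, S. Gopalakrishnan, R. Vasseur,
Subexponential decay of local correlations from diffusion-limited dephasing,
arXiv:2504.05380.

\bibitem{mjg} E. McCulloch, J. A. Jacoby, S. Gopalakrishnan, Long-lived local
quantum coherences from hydrodynamic large deviations, arXiv:2604.27074.

\bibitem{nvh} A. Nahum, S. Vijay, J. Haah, Operator spreading in random unitary
circuits, Phys. Rev. X 8 (2018), 021014.

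\bibitem{rpk} T. Rakovszky, F. Pollmann, C. W. von Keyserlingk, Diffusive
hydrodynamics of out-of-time-ordered correlators with charge conservation, Phys.
Rev. X 8 (2018), 031058.

\bibitem{rpk2} T. Rakovszky, F. Pollmann, C. W. von Keyserlingk, Sub-ballistic
growth of R\'enyi entropies due to diffusion, Phys. Rev. Lett. 122 (2019), 250602.

\bibitem{yada} T. Yada, Optimal scaling of unitary design formation in
$U(1)$-symmetric random circuits: a bottleneck slower than charge transport,
arXiv:2609.39458.

\end{thebibliography}
\end{document}
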